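\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
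\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Serre's problem for $\Out(F_n)$ and handlebody groups]
{Serre's problem: \\ Automorphisms of free groups and of handlebodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which automorphism groups of free groups, and which
handlebody groups, have a finite-index subgroup that is the fundamental
group of a smooth, quasi-projective complex variety. For $\Aut(F_n)$ and
$\Out(F_n)$ this happens only when $n\le 2$, and for handlebody groups
only in genus at most $1$. For $n\ge 3$, we also show that the homology
representation of every finite-index subgroup of $\Aut(F_n)$ is locally
rigid, up to characters. It follows that $\Aut(F_n)$ and $\Out(F_n)$
are not virtually K\"ahler, and that no open subgroup of their
profinite completions is the \'etale fundamental group of a smooth
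quasi-projective variety over an algebraically closed field of
characteristic zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}
\label{sect:intro}

\subsection{Quasi-projective groups}
A group is \emph{quasi-projective} if it is the fundamental group of a
smooth, connected, quasi-projective complex variety. Serre's problem asks
which groups are of this kind. By the Riemann existence theorem,
quasi-projectivity passes to subgroups of finite index. We call a group
\emph{virtually quasi-projective} if it has a quasi-projective subgroup of
finite index; this is an invariant of its commensurability class.

The mapping class group of a closed orientable surface is virtually
quasi-projective, thanks to the moduli spaces of curves with level
structure. This is what makes Hodge theory and Galois actions available
in its study. One would like to know whether the same is true of its
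closest relatives. These are the groups $\Aut(F_n)$ and $\Out(F_n)$,
where $F_n$ is free of rank $n$, and the mapping class group $\HH_g$ of a
three-dimensional handlebody of genus $g$. Our first result settles this
case of Serre's problem.

\begin{thm}
\label{thmA}
The groups $\Aut(F_n)$ and $\Out(F_n)$ are virtually quasi-projective if
and only if $n\le 2$. The handlebody group $\HH_g$ is virtually
quasi-projective if and only if $g\le 1$.
\end{thm}

This is proved in Sections \ref{sect:aut} and \ref{sect:handle}. The same
argument applies to any group through which the homology representation
$\rho\colon \Aut(F_n)\to \GL_n(\C)$ factors, provided $n\ge 3$; see
Corollary \ref{cor:between}.

\subsection{Obstructions from Hodge theory}
The closest earlier results are those of Simpson \cite{Si} and
Mochizuki \cite{Mo}. They showed that every representation of a
projective, respectively quasi-projective, group deforms to a variation
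of Hodge structure. They deduced that lattices such as $\SL_n(\Z)$, with
$n\ge 3$, cannot be split quotients of such groups.

To use this idea, one has to control the deformations of $\rho$. For the
full groups $\Aut(F_n)$ and $\Out(F_n)$, much is known: their
low-dimensional representations were studied by Potapchik and
Rapinchuk \cite{PR} and by Kielak \cite{Ki}, with the help of finite
subgroups. The difficulty lies with arbitrary subgroups of finite index.
These may be torsion-free, we have no usable generators for them, and they
have many more representations, as Grunewald and Lubotzky showed in
\cite{GL}.

We work instead with two commuting subgroups, which multiply one free
generator on the left and on the right by words in the others. Such
subgroups are familiar from the proof by Formanek and Procesi \cite{FP}
that $\Aut(F_n)$ is not linear. We show that the matrix algebra which they
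span cannot change under deformation, and that it is incompatible with any
non-degenerate Hermitian form. The argument makes sense for a general
configuration of subgroups, which we call a \emph{shear triple}; see
Theorem \ref{thm:obstruction}.

The group $\HH_2$ needs a different method, since its homology
representation is two-dimensional. There we use Arapura's theorem
\cite{Ar} on characteristic varieties, together with the homology of a
free abelian cover of the handlebody.

\subsection{Rigidity and profinite completions}
For free groups, we can describe the deformations of $\rho$ completely.

\begin{thm}
\label{thmB}
Let $n\ge 3$, and let $\Gamma$ be a subgroup of finite index in
$\Aut(F_n)$ or $\Out(F_n)$. Every representation in the connected
component of $\rho|_\Gamma$ in $\Hom(\Gamma,\GL_n(\C))$ is conjugate to
$\chi\otimes\rho|_\Gamma$, for some character
$\chi\colon\Gamma\to\C^*$.
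\end{thm}

Applying this at a suitably chosen prime, we find that the obstruction is
already visible in the finite quotients of $\Gamma$.

\begin{thm}
\label{thmC}
Let $\Gamma$ be as in Theorem \ref{thmB}.
\begin{enumerate}
\item \label{c1} $\Gamma$ is not the fundamental group of a compact
K\"ahler manifold.
\item \label{c2} The profinite completion $\widehat\Gamma$ is not the
\'etale fundamental group of a smooth, connected, quasi-projective variety
over an algebraically closed field of characteristic zero.
\end{enumerate}
\end{thm}

Both results are proved in Section \ref{sect:rigid}. We do not prove their
analogues for handlebody groups, nor do we treat fields of positive
characteristic.

\section{Representations of quasi-projective groups}
\label{sect:prel}

We first record the two facts about algebraic varieties on which
Theorem \ref{thmA} depends.

\subsection{Invariant Hermitian forms}
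All discrete groups will be countable. If $V$ is a finite-dimensional
complex vector space, we give $\Hom(G,\GL(V))$ the topology of pointwise
convergence. When $G$ is finitely generated, this is the classical
topology on an affine algebraic set, so its connected components are
path-connected.

\begin{theorem}[Mochizuki {\cite[Theorem 10.5]{Mo}}]
\label{thm:mochizuki}
If $G$ is quasi-projective, then every connected component of
$\Hom(G,\GL(V))$ contains the monodromy of a polarized complex variation
of Hodge structure. In particular, it contains a representation which
preserves a non-degenerate, possibly indefinite, Hermitian form on $V$.
\end{theorem}

\subsection{Free quotients}
For a finitely generated group $G$, write $\T_G=\Hom(G,\C^*)$, and let
\[
\V_1(G)=\{\chi\in\T_G \mid H_1(G;\C_\chi)\ne 0\}
\]
be the first characteristic variety. Suppose $G=\pi_1(X)$, with $X$
smooth and quasi-projective. By Arapura \cite[\S V.1]{Ar}, every
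positive-dimensional irreducible component of $\V_1(G)$ through $1$ has
the form $f^*\T_{\pi_1(C)}$, where $f\colon X\to C$ is a surjective
morphism to a smooth curve, with connected generic fiber. The following
consequence is well known; compare Catanese \cite{Ca}.

\begin{lemma}
\label{lem:pencil}
Let $\phi\colon G\to\Phi$ be an epimorphism from a quasi-projective group
to a non-abelian free group. Then $\ker\phi$ contains a finitely generated
subgroup $P$, normal in $G$, such that every abelian subgroup of $G/P$ is
cyclic.
\end{lemma}

\begin{proof}
The torus $\phi^*\T_\Phi$ lies in $\V_1(G)$, hence in
$f^*\T_{\pi_1(C)}$, for some $f$ as above. Let $P\subset G$ be the image
of the fundamental group of the generic fiber. It is finitely generated.

Over the complement $C^\circ$ of a finite set, $f$ is a fiber bundle. The
group $G$ is the quotient of $\pi_1(f^{-1}(C^\circ))$ by the meridians of
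the components of the deleted fibers. Thus $P$ is normal, and $G/P$ is the
quotient of $\pi_1(C^\circ)$ by powers of loops around the deleted points.
In other words, $G/P$ is the fundamental group of an orientable
$2$-orbifold.

Every character of $\Phi$ is trivial on $\phi(P)$. So $\phi(P)$ is a
finitely generated normal subgroup of infinite index in a free group, and
is therefore trivial. Since $G/P$ maps onto $\Phi$, the orbifold is
hyperbolic. Hence $G/P$ is a Fuchsian group, and its abelian subgroups are
cyclic.
\end{proof}

\section{Shear triples}
\label{sect:shear}

In this section we give an obstruction to quasi-projectivity which
survives passage to subgroups of finite index.

\subsection{Definitions}
Fix a complex vector space $V$ of dimension $n\ge 3$. For a hyperplane
$W\subset V$, set
\[
N(W)=\{x\in\End(V)\mid x(V)\subset W,\ x(W)=0\}\cong\Hom(V/W,W).
\]
This space has dimension $n-1$, and the product of any two of its elements
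is zero.

\begin{definition}
\label{def:shear}
Let $\rho\colon E\to\GL(V)$ be a representation of a group $E$. A
\emph{shear triple} for $\rho$ consists of subgroups $K,K',\Lambda$ of $E$
with the following properties.
\begin{enumerate}
\item[(S1)] $K$ is finitely generated, $K$ and $K'$ commute elementwise,
and $\Lambda$ normalizes both.
\item[(S2)] There is a hyperplane $W$ such that each of the sets
$\rho(K)-1$ and $\rho(K')-1$ spans $N(W)$. In particular, $\Lambda$ acts
on $N(W)$ by conjugation.
\item[(S3)] Every finite-index subgroup of $\Lambda$ acts irreducibly on
$N(W)$, and preserves no non-zero symmetric bilinear form on it.
\item[(S4)] Each of $K$ and $K'$ contains a conjugate, in $E$, of an
element of $\Lambda$ whose action on $N(W)$ has infinite order.
\end{enumerate}
\end{definition}

Every $E$-conjugate of a shear triple is again a shear triple. Now fix a
normal subgroup $\Gamma\subset E$ of finite index $m$, and use the
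subscript $\Gamma$ for intersection with $\Gamma$.

\begin{definition}
\label{def:standard}
A representation $\sigma\colon\Gamma\to\GL(V)$ is \emph{standard} on
$(K,K',\Lambda)$ if there is a hyperplane $W_\sigma$ such that
\[
\spn\sigma(K_\Gamma)=\spn\sigma(K'_\Gamma)=\C\cdot 1\oplus N(W_\sigma),
\]
and the $\Lambda_\Gamma$-module $N(W_\sigma)$, with action given by
conjugation through $\sigma$, is isomorphic to $N(W)$.
\end{definition}

Let $\ZZ\subset\Hom(\Gamma,\GL(V))$ be the set of representations which
are standard on all the $E$-conjugates of $(K,K',\Lambda)$. Since
$\rho(k^m)-1=m(\rho(k)-1)$ for $k$ in $K$ or $K'$, we have
$\rho|_\Gamma\in\ZZ$.

\subsection{Deforming a standard representation}
We show that $\ZZ$ is a union of connected components.

\begin{lemma}
\label{lem:open}
The set $\ZZ$ is open.
\end{lemma}

\begin{proof}
If $\sigma$ is standard on a triple, then it is standard on all its
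$\Gamma$-conjugates. The $E$-conjugates fall into finitely many
$\Gamma$-orbits, so it is enough to treat one triple.

Let $\sigma_0$ be standard on $(K,K',\Lambda)$, and let $\sigma$ be close
to $\sigma_0$. The spaces
\[
R=\spn\sigma(K_\Gamma),\qquad R'=\spn\sigma(K'_\Gamma)
\]
are commuting subalgebras of $\End(V)$. Pick $e\in V\setminus
W_{\sigma_0}$. There are $k_1,\dots,k_n\in K_\Gamma$ such that the vectors
$\sigma_0(k_i)e$ form a basis of $V$, and this remains true for $\sigma$.
Thus $Re=V$, and likewise $R'e=V$. An endomorphism commuting with $R'$ is
therefore determined by its value at $e$. It follows that $\dim R=n$ and
that $R$ is the full commutant of $R'$. By symmetry, $R'$ is the full
commutant of $R$.

In particular, $R$ has basis $\sigma(k_1),\dots,\sigma(k_n)$, and so
varies continuously with $\sigma$. The same is true of
\[
R^0=\{x\in R\mid\tr x=0\},
\]
which has dimension $n-1$, since $1\in R$. For $\sigma=\sigma_0$, we have
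$R^0=N(W_{\sigma_0})$. Conjugation gives a continuous family of
representations of $\Lambda_\Gamma$ on the spaces $R^0$. Irreducibility,
and the absence of a non-zero invariant symmetric form, are open
conditions. By (S3), both hold for $R^0$ when $\sigma$ is close to
$\sigma_0$.

Hence the invariant form $\tr(xy)$ vanishes on $R^0$, which means that
$R^0$ is closed under multiplication. All powers of an element of $R^0$
then have trace zero. So $R^0$ consists of nilpotent matrices, and is a
nilpotent algebra. Thus $(R^0)^2$ is a proper $\Lambda_\Gamma$-submodule
of $R^0$, and must be zero.

Set $W_\sigma=R^0e$. Then $V=\C e\oplus W_\sigma$ and
$R^0W_\sigma=0$, so $R^0\subset N(W_\sigma)$. The dimensions agree, and
so $R=\C\oplus N(W_\sigma)$. As this algebra is commutative, it is
contained in its commutant $R'$. Hence $R'=R$.

It remains to identify the module. For $k\in K_\Gamma$, write
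$\sigma(k)=c(k)(1+\tau(k))$, with $c(k)\in\C^*$ and
$\tau(k)\in N(W_\sigma)$. Then $\tau$ is a $\Lambda_\Gamma$-equivariant
homomorphism, and it induces a surjection
\[
H_1(K_\Gamma;\C)\longrightarrow N(W_\sigma).
\]
The module on the left does not depend on $\sigma$, and is
finite-dimensional by (S1). It has only finitely many irreducible
quotients up to isomorphism, and these are distinguished by their
characters. Since the character of $N(W_\sigma)=R^0$ varies continuously,
we have $N(W_\sigma)\cong N(W_{\sigma_0})$ for $\sigma$ close to
$\sigma_0$.
\end{proof}

\begin{lemma}
\label{lem:closed}
The set $\ZZ$ is closed.
\end{lemma}

\begin{proof}
Suppose $\sigma_i\to\sigma$, with $\sigma_i\in\ZZ$. Let
$(K,K',\Lambda)$ denote any one of the conjugate triples. After passing to
a subsequence, the hyperplanes $W_{\sigma_i}$ converge to a hyperplane
$W_\infty$. Then $\sigma(K_\Gamma)$ and $\sigma(K'_\Gamma)$ lie in
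$\C\oplus N(W_\infty)$, and $\sigma(\Lambda_\Gamma)$ preserves
$W_\infty$. The module $N(W_\infty)$ has the same character as the
irreducible module $N(W)$, so the two are isomorphic. In particular:
\begin{equation}
\label{eq:nonscalar}
\text{if $\lambda\in\Lambda_\Gamma$ acts non-trivially on $N(W)$, then
$\sigma(\lambda)$ is not a scalar.}
\end{equation}

Statement \eqref{eq:nonscalar} holds for every conjugate triple. Let
$k\in K$ be the element given by (S4). Applying \eqref{eq:nonscalar} to
the corresponding conjugate of $\Lambda$, we see that $\sigma(k^m)$ is not
a scalar. Thus $\spn\sigma(K_\Gamma)\cap N(W_\infty)$ is a non-zero
$\Lambda_\Gamma$-submodule, and so equals $N(W_\infty)$. The same argument
applies to $K'$.
\end{proof}

\subsection{The obstruction}

\begin{theorem}
\label{thm:obstruction}
Suppose $\rho\colon E\to\GL(V)$ admits a shear triple, and
$\dim V\ge 3$. If $\Gamma\subset E$ has finite index, then $\rho|_\Gamma$
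does not factor as $\Gamma\to G\to\GL(V)$ with $G$ quasi-projective.
\end{theorem}

\begin{proof}
Suppose it does. Replacing $\Gamma$ by a smaller subgroup, we may assume
that it is normal. By Theorem \ref{thm:mochizuki}, the given
representation of $G$ can be joined by a path to one which preserves a
non-degenerate Hermitian form. Pull this path back to $\Gamma$. By Lemmas
\ref{lem:open} and \ref{lem:closed}, its endpoint $\sigma$ lies in $\ZZ$.

The adjoint of $\sigma(k)$ is $\sigma(k^{-1})$. So the algebra
$\spn\sigma(K_\Gamma)$ is stable under taking adjoints, and so is its set
of nilpotent elements, $N(W_\sigma)$. The common kernel of the elements of
$N(W_\sigma)$ is therefore the orthogonal complement of the sum of their
images. This says that $W_\sigma=W_\sigma^\perp$. Hence $n-1=1$, a
contradiction.
\end{proof}

Condition (S4) was used only in Lemma \ref{lem:closed}. It cannot be
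dropped.

\begin{example}
\label{ex:elliptic}
Let $E=(\Z^2\times\Z^2)\rtimes\SL_2(\Z)$. Let $\rho\colon E\to\GL_3(\C)$
send $(u,v,g)$ to the matrix of the affine map $z\mapsto gz+u+v$. The
three displayed factors of $E$ satisfy (S1)--(S3). Yet $E$ has a
quasi-projective subgroup of finite index, namely the fundamental group of
the fiber square of the universal elliptic curve of level $3$. Here the
translation part of $\rho$ can be scaled down to zero.
\end{example}

\section{Automorphism groups of free groups}
\label{sect:aut}

We now apply the obstruction to the action $\rho$ of $\Aut(F_n)$ on
$V=H_1(F_n;\C)$.

\subsection{Left and right multiplications}
\label{subsec:lr}
Assume $n\ge 3$, and choose a free decomposition
$F_n=A*\langle x\rangle$. Let $K$ and $K'$ be the groups of automorphisms
which fix $A$ pointwise and send $x$ to $ax$, respectively to $xa$, for
some $a\in A$. Let $\Lambda$ be the copy of $\Aut(A)$ which fixes $x$.

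\begin{prop}
\label{prop:aut}
The groups $(K,K',\Lambda)$ form a shear triple for $\rho$.
\end{prop}

\begin{proof}
Conditions (S1) and (S2) are immediate, with $W=H_1(A;\C)$. The group
$\Lambda$ acts on $N(W)\cong W$ through the whole of $\GL_{n-1}(\Z)$. The
Zariski closure of any finite-index subgroup of the latter contains
$\SL(W)$. Since $\dim W\ge 2$, this gives (S3).

Let $y,z$ be distinct members of a basis of $A$. Interchanging $x$ and
$z$ conjugates the automorphisms $x\mapsto yx$ and $x\mapsto xy$ to
$z\mapsto yz$ and $z\mapsto zy$. These belong to $\Lambda$, and act on $W$
with infinite order. This gives (S4).
\end{proof}

\begin{corollary}
\label{cor:between}
Let $n\ge 3$. If $\rho$ factors as $\Aut(F_n)\to E'\to\GL_n(\C)$, then
$E'$ is not virtually quasi-projective.
\end{corollary}

\begin{proof}
Given $G\subset E'$ of finite index, apply Theorem \ref{thm:obstruction}
to its preimage in $\Aut(F_n)$.
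\end{proof}

The corollary applies to $\Aut(F_n)$ and $\Out(F_n)$. It also applies to
the automorphism groups of the free nilpotent and free solvable groups of
rank at least $3$.

\subsection{Small rank}
For $n\le 1$, the groups $\Aut(F_n)$ and $\Out(F_n)$ are finite. The group
$\Out(F_2)=\GL_2(\Z)$ is virtually free, hence virtually the fundamental
group of an affine curve. By \cite{DFG}, the quotient of the braid group
on four strands by its center has index $2$ in $\Aut(F_2)$. So
$\Aut(F_2)$ contains with finite index the fundamental group of the moduli
space $M_{0,5}$. This proves the first half of Theorem \ref{thmA}.

\section{Handlebody groups}
\label{sect:handle}

Let $M$ be an oriented handlebody of genus $g$. We view $\HH_g$ as the
group of mapping classes of $\partial M$ which extend over $M$. Fixing a
disc $D\subset\partial M$ pointwise, we obtain in the same way a group
$\HH_g^1$, which maps to $\HH_g$. Both groups act on $V=H_1(M;\C)$, and we
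again write $\rho$ for this action. We refer to \cite{He} and \cite{FM}
for background. The group $\HH_0$ is trivial, and $\HH_1$ is virtually
$\Z=\pi_1(\C^*)$, so we assume $g\ge 2$.

\subsection{Sliding the feet of a handle}
\label{subsec:feet}
Let $\Sigma$ be a compact, connected, oriented surface with non-empty
boundary and $b_1(\Sigma)=g-1$. Let $B$ be a closed disc in its interior.
We use the model
\[
M=(\Sigma\times[0,1])\cup(B\times[1,2])\subset\Sigma\times\R/2\Z,
\]
with $D\subset\partial\Sigma\times(0,1)$. Then $V=W\oplus\C t$, where
$W=H_1(\Sigma;\C)$ and $t$ is the class of $\{b\}\times\R/2\Z$, for a
point $b\in B$.

Let $S$ be $\Sigma$ with the interior of $B$ removed, and let $\Mod(S)$
be its mapping class group relative to the boundary. The disjoint
subsurfaces $S\times\{0\}$ and $S\times\{1\}$ of $\partial M$ give
homomorphisms $\iota_0,\iota_1$ from $\Mod(S)$ to the mapping class group
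of $(\partial M,D)$. Their images commute.

If $\varphi_0,\varphi_1\in\Mod(S)$ have the same image in
$\Mod(\Sigma)$, then $\iota_0(\varphi_0)\iota_1(\varphi_1)\in\HH_g^1$.
Indeed, an isotopy $\varphi_s$ between them gives the extension
$(z,s)\mapsto(\varphi_s(z),s)$ on $\Sigma\times[0,1]$, and we take the
identity on $B\times[1,2]$.

The kernel $\Pi$ of $\Mod(S)\to\Mod(\Sigma)$ is the disc-pushing group. It
is a quotient of the fundamental group of the unit tangent bundle of
$\Sigma$, and so is finitely generated. Define subgroups of $\HH_g^1$ by
\begin{equation}
\label{eq:htriple}
K=\iota_1(\Pi),\qquad K'=\iota_0(\Pi),\qquad
\Lambda=\{\iota_0(\varphi)\iota_1(\varphi)\mid\varphi\in\Mod(S)\}.
\end{equation}

If $\gamma\subset\Sigma$ is a simple closed curve crossing $B$ in one arc,
let $\gamma_\pm$ be the boundary curves of an annular neighborhood of
$\gamma\cup B$. Writing $T_c$ for the Dehn twist about $c$, set
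$P_\gamma=T_{\gamma_+}T_{\gamma_-}^{-1}\in\Pi$. This element pushes $B$
once around $\gamma$. So each $\iota_j(P_\gamma)$ sends $t$ to
$t\pm[\gamma]$.

\subsection{Odd genus}
Suppose $g=2h+1\ge 3$, and take $\Sigma$ of genus $h$ with one boundary
component.

\begin{prop}
\label{prop:odd}
The groups \eqref{eq:htriple} form a shear triple for
$\rho\colon\HH_g^1\to\GL(V)$.
\end{prop}

\begin{proof}
Condition (S1) follows from the construction. Elements of $K$ and $K'$ act
trivially on $W$ and on $V/W$. The classes $[\gamma]$ span $W$, so (S2)
holds. The group $\Lambda$ fixes $t$, and acts on $N(W)\cong W$ through
the whole of $\Sp(2h,\Z)$. Finite-index subgroups of the latter are
Zariski dense in $\Sp(W)$, which gives (S3).

For (S4), consider the following configuration. Take a handlebody $M'$ of
genus $g-1$, and an annulus $Y\subset\partial M'$ whose core meets some
properly embedded disc transversally in one point. Attach a $1$-handle to
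$M'$, with one foot inside $Y$ and the other outside. Mark a disc $D$
disjoint from $Y$ and from the feet. We call the product of opposite Dehn
twists about the two components of $\partial Y$ a \emph{slide}.

Any two slides are conjugate in $\HH_g^1$, up to inversion. To see this,
note that a regular neighborhood of the union of $Y$ and the transverse
disc is a solid torus, in which $Y$ is longitudinal. The handlebody $M'$
is the boundary connected sum of this solid torus with a handlebody of
genus $g-2$. So the pair $(M',Y)$ is unique up to orientation-preserving
diffeomorphism. Since $Y$ and $\partial M'\setminus Y$ are connected, the
two feet and $D$ can then be moved into a standard position.

If $\gamma$ is non-separating, both $\iota_0(P_\gamma)$ and
$\iota_1(P_\gamma)$ are slides. Here $M'=\Sigma\times[0,1]$, and the
transverse disc is the product of $[0,1]$ with a properly embedded arc
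which crosses $\gamma$ once.

To find a slide in $\Lambda$, choose a properly embedded, non-separating
arc $\alpha\subset\Sigma\setminus B$, with $\alpha\times[0,1]$ disjoint
from $D$. Cutting $\Sigma$ along $\alpha$ gives a connected surface
$\Sigma'$ with two boundary circles, each containing one copy of $\alpha$.
The disc $D$ lies over one of these circles. Let $c$ be a curve parallel
and close to the other.

Now cut $M$ along $\alpha\times[0,1]$, to get a handlebody $M'$. The
curves $c\times\{0\}$ and $c\times\{1\}$ bound an annulus
$Y\subset\partial M'$, which misses $D$ and contains exactly one copy of
$\alpha\times[0,1]$. An arc in $\Sigma'\setminus B$ joining the two
boundary circles gives a disc meeting the core of $Y$ once. The surfaces
$S\times\{0\}$ and $S\times\{1\}$ inherit opposite orientations from
$\partial M$. Hence $\iota_0(T_c)\iota_1(T_c)\in\Lambda$ is a slide. As
$c$ is non-separating in $\Sigma$, this element acts on $W$ with infinite
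order. This proves (S4).
\end{proof}

Given $G\subset\HH_g$ of finite index, apply Theorem
\ref{thm:obstruction} to its preimage in $\HH_g^1$. We conclude that
$\HH_g$ is not virtually quasi-projective, for odd $g\ge 3$.

\subsection{Even genus}
Let $g\ge 4$ be even. We reduce to genus $g-1$ by means of a
representation on twisted homology, of the kind studied in \cite{GL}.

Write $M$ as the boundary connected sum of a handlebody of genus $g-1$ and
a solid torus. Extension by the identity gives a homomorphism
$j\colon\HH_{g-1}^1\to\HH_g$. Let $F=\pi_1(M)=A*\langle x\rangle$ be the
corresponding decomposition, and define $\chi\colon F\to\{\pm1\}$ by
$\chi(A)=1$ and $\chi(x)=-1$. In the twisted chain complex of a wedge of
circles, the generators of $A$ are cycles, while $x$ has non-zero
boundary. So the inclusion of $A$ induces an isomorphism
\[
\Z^{g-1}=H_1(A;\Z)\xrightarrow{\ \cong\ }H_1(F;\Z_\chi).
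\]

The stabilizer of $\chi$ in $\Aut(F)$ acts on this lattice, and inner
automorphisms act by $\pm1$. Thus a finite-index subgroup of $\Out(F)$
maps to $\GL_{g-1}(\Z)/\{\pm1\}$. The principal congruence subgroup
$\Delta$ of level $3$ embeds in this quotient, with finite index. We
therefore get a homomorphism $r$ from a finite-index subgroup of $\HH_g$
to $\Delta$. By naturality, $r(j(\varphi))=\rho(\varphi)$ for every
$\varphi\in\HH_{g-1}^1$ with $\rho(\varphi)\in\Delta$.

Suppose $G\subset\HH_g$ is quasi-projective and of finite index. After
shrinking $G$, we may assume that $r$ is defined on it. The restriction of
$\rho$ to $j^{-1}(G)\cap\rho^{-1}(\Delta)$ then factors through $G$. This
contradicts Theorem \ref{thm:obstruction} and Proposition \ref{prop:odd}.

\subsection{Genus two}
Let $g=2$ and $H=H_1(M;\Z)$, written multiplicatively. The map
$\rho\colon\HH_2\to\Out(F_2)=\GL_2(\Z)$ is onto; see \cite{He}. Its kernel
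$\mathcal{T}$ is not finitely generated, by a theorem of McCullough
\cite{Mc}. We need a refinement of this fact. Following his approach, we
obtain it from the homology of a cover.

If $\mu$ bounds a non-separating disc in $M$, the complement of that disc
is a solid torus. Let $y_\mu\in H$ be the class of its core. This is a
primitive element, well defined up to inversion.

\begin{lemma}
\label{lem:psi}
There is a homomorphism $\psi$ from $\mathcal{T}$ to the additive group of
$\Z H$ such that, for every such $\mu$,
\[
\psi(T_\mu)=\pm(2-y_\mu-y_\mu^{-1}).
\]
\end{lemma}

\begin{proof}
Let $\widetilde M$ be the maximal abelian cover of $M$. The module
$H_1(\widetilde M)$ is free of rank one over $\Z H$, generated by a lift
of the commutator of any basis of $\pi_1(M)$. The map
$i\colon H_1(\partial\widetilde M)\to H_1(\widetilde M)$ is onto. Choose
$z$ such that $i(z)$ is a generator, and consider the equivariant
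intersection form
\[
\langle u,v\rangle=\sum_{h\in H}(u\cdot hv)\,h
\]
on $H_1(\partial\widetilde M)$. If $i(u)=0$, then $u$ bounds in
$\widetilde M$, so $\langle u,v\rangle$ depends only on $u$ and $i(v)$.

An element $f\in\mathcal{T}$ induces an inner automorphism of $\pi_1(M)$.
It therefore has a unique lift $\tilde f$ acting trivially on
$H_1(\widetilde M)$. These lifts are compatible with composition, commute
with $H$, and preserve the form. Set
$\psi(f)=\langle\tilde fz-z,z\rangle$. Since $i(\tilde f_2z-z)=0$ and
$i(\tilde f_1^{-1}z)=i(z)$, we have
\[
\psi(f_1f_2)=\langle\tilde f_2z-z,\tilde f_1^{-1}z\rangle+\psi(f_1)
=\psi(f_2)+\psi(f_1).
\]

Let $\tilde\mu$ be a lift of $\mu$, and put
$q=\langle z,\tilde\mu\rangle$. The preferred lift of $T_\mu$ twists about
all the curves $h\tilde\mu$, and so sends $z$ to $z\pm q\tilde\mu$. Hence
$\psi(T_\mu)=\pm q\bar q$, where the bar is induced by inversion in $H$.

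Choose a basis $x,y$ of $\pi_1(M)$ such that $x$ crosses the disc bounded
by $\mu$ once, and $y$ misses it. A lift of $[x,y]$ crosses exactly two
lifts of the disc, with opposite signs, and these differ by $y_\mu$. Thus
$q=\pm h(1-y_\mu)$ for some $h\in H$, and the formula follows.
\end{proof}

\begin{prop}
\label{prop:two}
The group $\HH_2$ is not virtually quasi-projective.
\end{prop}

\begin{proof}
Suppose $G\subset\HH_2$ is quasi-projective and of finite index. After
shrinking $G$, we may assume that it is normal, of index $m$, and that
$\rho(G)$ is a non-abelian free group. Let $P\subset G\cap\mathcal{T}$ be
the subgroup given by Lemma \ref{lem:pencil}.

Use the model of \S\ref{subsec:feet}, with $\Sigma$ an annulus and
$\gamma$ its core. Let $\mu=\partial B\times\{1\}$ and
$k=\iota_1(P_\gamma)$. The elements $T_\mu^m$ and $k^m$ commute, so their
images generate a cyclic subgroup of $G/P$. Since $\rho(k^m)$ has infinite
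order, $\rho$ is injective on this cyclic group. But $\rho(T_\mu^m)=1$.
Hence $T_\mu^m\in P$.

As $P$ is normal, it contains $T_{\varphi(\mu)}^m$ for all
$\varphi\in G$. The classes $y_{\varphi(\mu)}=\rho(\varphi)(y_\mu)$ take
infinitely many values. By Lemma \ref{lem:psi}, the abelian group
$\psi(P)$ has infinite rank. This is impossible, since $P$ is finitely
generated.
\end{proof}

This completes the proof of Theorem \ref{thmA}.

\section{Rigidity and profinite completions}
\label{sect:rigid}

We return to $E=\Aut(F_n)$ and $V=H_1(F_n;\C)$, with $n\ge 3$, and
identify the set $\ZZ$ of Section \ref{sect:shear}.

\subsection{Centers of transvections}
Let $\Gamma\subset E$ be normal, of finite index $m$, and let
$\sigma\in\ZZ$. Thus $\sigma$ is standard on the triple of
\S\ref{subsec:lr}, for every decomposition $F_n=A*\langle x\rangle$.

A \emph{transvection} is a map $1+v\otimes f$, with $v\ne0$, $f\ne0$ and
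$f(v)=0$. The line $\C v$ is the \emph{center} of this map, and of its
non-zero scalar multiples. An element of a free group is \emph{primitive}
if it belongs to a basis. We use the same letter for an element of $F_n$
and for its homology class.

Fix a decomposition $F_n=A*\langle x\rangle$. Choosing a linear form with
kernel $W_\sigma$ identifies $N(W_\sigma)$ with $W_\sigma$. The module
isomorphism of Definition \ref{def:standard} then becomes an injective
linear map
\[
\theta_A\colon H_1(A;\C)\longrightarrow V
\]
with image $W_\sigma$. By Schur's lemma, it is unique up to a scalar. For
$\lambda\in\Lambda_\Gamma$, the maps $\sigma(\lambda)\theta_A$ and
$\theta_A\rho(\lambda)$ are proportional.

\begin{lemma}
\label{lem:centers}
With this notation, the following hold.
\begin{enumerate}
\item \label{t1} Let $y$ be primitive in $A$, and let $\ell\in K_\Gamma$
send $x$ to $y^mx$. Then $\sigma(\ell)$ is a multiple of a transvection
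with center $\C\theta_A(y)$.
\item \label{t2} Up to a scalar, $\theta_A$ depends only on $A$, and not
on $x$.
\item \label{t3} Suppose $F_n=C*\langle x\rangle*\langle x'\rangle$. Set
$A=C*\langle x'\rangle$ and $A'=C*\langle x\rangle$. Then $\theta_A$ and
$\theta_{A'}$ are proportional on $H_1(C;\C)$, and their images are
different.
\end{enumerate}
\end{lemma}

\begin{proof}
Part \eqref{t1}. Extend $y$ to a basis $y,y_2,\dots,y_{n-1}$ of $A$. The
automorphism $\ell$ fixes $y_2$, and preserves the free factor generated
by the remaining basis elements of $F_n$. It acts non-trivially on the
homology of that factor. Since $\sigma$ is standard on the corresponding
triple, $\sigma(\ell)$ is not a scalar.

So $\sigma(\ell)$ is a multiple of $1+\tau$, with
$0\ne\tau\in N(W_\sigma)$. The automorphisms $y_j\mapsto y^my_j$ lie in
$\Lambda_\Gamma$ and commute with $\ell$, so they fix $\tau$. Their only
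common fixed vectors in $H_1(A;\C)$ are the multiples of $y$. The claim
follows.

Part \eqref{t2}. We use the following observation. Two injective linear
maps which send each primitive class to the same line are proportional.
Indeed, it is enough to test this on a basis and on its pairwise sums.

The elements complementary to $A$ are those of the form $ax^{\pm1}b$,
with $a,b\in A$. Replacing $x$ by $x^{-1}$ exchanges $K$ and $K'$ and
leaves $\Lambda$ unchanged, so it does not affect $\theta_A$. If
$x'=axb$, the automorphism $x'\mapsto y^mx'$ is the same as
$x\mapsto(a^{-1}ya)^mx$. By Part \eqref{t1}, the two versions of
$\theta_A$ send $y$ to the same line. Hence they are proportional.

Part \eqref{t3}. Let $y$ be primitive in $C$, and let $\ell$ be as in
Part \eqref{t1}. Then $\ell$ fixes $x'$, preserves $A'$, and acts on
$H_1(A';\C)$ as a transvection with center $\C y$. So the restriction of
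$\sigma(\ell)$ to the image of $\theta_{A'}$ is a multiple of a
transvection with center $\C\theta_{A'}(y)$. Comparing with
Part \eqref{t1}, we get $\C\theta_{A'}(y)=\C\theta_A(y)$, and
proportionality follows. Finally, $\sigma(\ell)$ is scalar on the image of
$\theta_A$, but not on the image of $\theta_{A'}$.
\end{proof}

\begin{lemma}
\label{lem:glue}
There is an element $\Theta\in\GL(V)$ whose restriction to $H_1(A;\C)$ is
proportional to $\theta_A$, for every free factor $A$ of rank $n-1$.
\end{lemma}

\begin{proof}
Fix a basis $x_1,\dots,x_n$ of $F_n$. Let $A_i$ be the subgroup generated
by the $x_j$ with $j\ne i$, and write $\theta_i=\theta_{A_i}$. We first
show that the $\theta_i$ can be scaled to agree on their common domains.

If $n\ge 4$, use Lemma \ref{lem:centers}\eqref{t3} to make each $\theta_i$
agree with $\theta_1$. For distinct $i,j>1$, the maps $\theta_i$ and
$\theta_j$ then agree on $x_k$, for any $k\notin\{1,i,j\}$. They are
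proportional on their common domain, so they agree there.

If $n=3$, we can arrange that
\[
\theta_3(x_1)=v_1,\quad \theta_3(x_2)=\theta_1(x_2)=v_2,\quad
\theta_1(x_3)=\theta_2(x_3)=v_3,\quad \theta_2(x_1)=cv_1,
\]
for some $c\in\C^*$. The $v_i$ form a basis of $V$, since $\theta_1$ and
$\theta_3$ have different images. Put
\[
y_3=x_1x_2^{-1},\qquad y_1=x_2x_3^{-1},\qquad y_2=x_3x_1^{-1}.
\]
As $y_3y_1y_2=1$, any two of these elements generate the same subgroup
$A$. The triple $(y_3,y_1,x_2)$ is a basis of $F_3$, and
$A_3=\langle y_3,x_2\rangle$. By Lemma \ref{lem:centers}\eqref{t3}, the
vector $\theta_3(y_3)=v_1-v_2$ lies in the image of $\theta_A$. By cyclic
symmetry, so do $v_2-v_3$ and $v_3-cv_1$. This image is two-dimensional,
which forces $c=1$.

In either case, the $\theta_i$ are restrictions of a single linear map
$\Theta\colon V\to V$. Its image contains two different hyperplanes, so it
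is invertible.

Any two hyperplanes of $V$ meet non-trivially. Hence $\Theta$ is
determined, up to a scalar, by any two of the factors $A_i$. Permuting or
inverting basis elements preserves the set of these factors, while
replacing $x_1$ by $x_1x_2$ preserves $A_1$ and $A_3$. By Nielsen's
theorem, such moves connect all bases. Thus $\Theta$ is independent of the
basis, up to a scalar, and the lemma follows.
\end{proof}

\subsection{Local rigidity}

\begin{proof}[Proof of Theorem \ref{thmB}]
By pulling back representations, it is enough to treat subgroups of
$\Aut(F_n)$. Suppose first that $\Gamma$ is normal. By Lemmas
\ref{lem:open} and \ref{lem:closed}, every $\sigma$ in the component of
$\rho|_\Gamma$ lies in $\ZZ$.

Let $y\in F_n$ be primitive, and choose an automorphism $\ell$ for $y$ as
in Lemma \ref{lem:centers}\eqref{t1}. For $\gamma\in\Gamma$, the element
$\gamma\ell\gamma^{-1}$ is an automorphism of the same kind for
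$\gamma(y)$. The center of $\sigma(\gamma\ell\gamma^{-1})$ is the image
under $\sigma(\gamma)$ of the center of $\sigma(\ell)$. By Lemma
\ref{lem:glue}, this means that
\[
\C\,\sigma(\gamma)\Theta y=\C\,\Theta\rho(\gamma)y .
\]
As this holds for all primitive $y$, the maps
$\Theta^{-1}\sigma(\gamma)\Theta$ and $\rho(\gamma)$ are proportional.
Their ratio is a character of $\Gamma$.

In general, apply this to the normal core $\Gamma_0$ of $\Gamma$. After a
conjugation, $\sigma$ and $\rho$ induce the same map
$\Gamma_0\to\PGL(V)$. For $\gamma\in\Gamma$, the element
$\rho(\gamma)^{-1}\sigma(\gamma)$ then centralizes the image of this map,
which is Zariski dense in $\PGL(V)$. Hence it is a scalar.
\end{proof}

Let $G$ be finitely generated, and let $\Bbbk$ be an algebraically closed
field of characteristic zero. Call a representation $G\to\SL_n(\Bbbk)$
\emph{rigid} if it is irreducible and its conjugacy class is Zariski open
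in $\Hom(G,\SL_n(\Bbbk))$. The conjugacy class of an irreducible
representation is closed and connected. So a rigid class is a connected
component, and there are only finitely many of them.

\begin{corollary}
\label{cor:rigid}
Let $\Gamma$ be as in Theorem \ref{thmB}, and suppose
$\rho(\Gamma)\subset\SL_n(\Z)$. Then $\rho|_\Gamma$ is rigid over $\C$.
\end{corollary}

\begin{proof}
There are finitely many characters with $\chi^n=1$. By Theorem
\ref{thmB}, the component of $\rho|_\Gamma$ in $\Hom(\Gamma,\SL_n(\C))$ is
therefore a finite union of closed conjugacy classes. Being connected, it
is a single class.
\end{proof}

\subsection{K\"ahler groups and \'etale fundamental groups}
The last step combines Chebotarev's theorem with an observation of
Simpson \cite[\S4]{Si}: Hodge theory constrains all the Galois conjugates
of a rigid representation at once.

\begin{lemma}
\label{lem:traces}
Let $G$ be quasi-projective. The traces of all rigid representations
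$\sigma\colon G\to\SL_n(\C)$ generate a finite Galois extension
$L\subset\C$ of $\Q$. Moreover, each such $\sigma$ satisfies
\[
\tr\sigma(\gamma^{-1})=\overline{\tr\sigma(\gamma)}
\quad\text{for all $\gamma\in G$.}
\]
\end{lemma}

\begin{proof}
The finitely many rigid classes are permuted by $\Aut(\C)$. So their
traces are algebraic, and the field $L$ is normal over $\Q$. It is
finitely generated, since $G$ is.

By Theorem \ref{thm:mochizuki}, there is a path $\sigma_s$ in
$\Hom(G,\GL_n(\C))$ from $\sigma$ to a representation $\sigma_1$ which
preserves a non-degenerate Hermitian form. Choose a path of characters
$\chi_s$ with $\chi_0=1$ and $\chi_s^n=\det\sigma_s$. By rigidity,
$\chi_1^{-1}\sigma_1$ is conjugate to $\sigma$. Since
$|\det\sigma_1|=1$, the character $\chi_1$ is unitary. So $\sigma$ also
preserves a non-degenerate Hermitian form, which gives the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
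Passing to a finite cover, we may assume that
$\rho(\Gamma)\subset\SL_n(\Z)$. This image is Zariski dense in $\SL_n$.
As $n\ge 3$, it follows that
\begin{equation}
\label{eq:notdual}
\tr\rho(\gamma)\ne\tr\rho(\gamma^{-1})
\quad\text{for some $\gamma\in\Gamma$.}
\end{equation}

Part \eqref{c1}. By Simpson \cite[Lemma 4.5]{Si}, a reductive
representation of the fundamental group of a compact K\"ahler manifold,
rigid as a representation into its Zariski closure, comes from a polarized
complex variation of Hodge structure. By Corollary \ref{cor:rigid},
$\rho|_\Gamma$ would then preserve a non-degenerate Hermitian form. Its
traces are real, so this contradicts \eqref{eq:notdual}.

Part \eqref{c2}. Suppose the statement fails. By the Lefschetz principle
and the comparison theorem, $\widehat\Gamma\cong\widehat G$ for some
quasi-projective group $G$. For each prime $p$, we obtain a representation
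\[
\rho_p\colon G\longrightarrow\widehat G\cong\widehat\Gamma
\longrightarrow\SL_n(\Z_p).
\]
Its image is dense in an open subgroup, so it is absolutely irreducible.

We claim that $\rho_p$ is rigid over $\overline\Q_p$. If not, some
irreducible component of $\Hom(G,\SL_n(\overline\Q_p))$ passes through
$\rho_p$ without lying in its conjugacy class. A proper closed subvariety
of this component is nowhere dense in the $p$-adic topology. So, for each
$k\ge1$, there is a representation $\sigma\colon G\to\SL_n(\mathcal O)$
which is congruent to $\rho_p$ modulo $p^k$, but not conjugate to it. Here
$\mathcal O$ is the ring of integers of a finite extension of $\Q_p$.

The group $\SL_n(\mathcal O)$ is profinite, so $\sigma$ extends to
$\widehat G$. Restricting to $\Gamma$, we get a representation congruent
to $\rho$ modulo $p^k$. By Corollary \ref{cor:rigid} and an isomorphism
$\C\cong\overline\Q_p$, the conjugacy class of $\rho|_\Gamma$ is Zariski
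open over $\overline\Q_p$. Thus, for large $k$, this restriction is
conjugate to $\rho|_\Gamma$. By density, $\sigma$ is conjugate to
$\rho_p$. This contradiction proves the claim.

Let $L$ be the field given by Lemma \ref{lem:traces}; it does not depend
on $p$. By Chebotarev's theorem, $L$ has an unramified prime
$\mathfrak p$, over some $p$, whose Frobenius element is complex
conjugation. Choose an isomorphism $\iota\colon\overline\Q_p\to\C$ such
that $\iota^{-1}|_L$ induces $\mathfrak p$.

The representation $\iota\rho_p$ is rigid, so its traces lie in
$L\cap\iota(\Q_p)$. This is the decomposition field of $\mathfrak p$, and
it is fixed by complex conjugation. By Lemma \ref{lem:traces},
$\tr\rho_p(\gamma)=\tr\rho_p(\gamma^{-1})$ for all $\gamma\in G$. By
continuity, the same identity holds on $\widehat G\cong\widehat\Gamma$,
contradicting \eqref{eq:notdual}.
\end{proof}

\end{document}
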